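\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem{cnjctr}[thrm]{Conjecture}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dist}{dist}

\title[Sharp large value estimates above $N^{35/48}$]{Sharp large value estimates for long Dirichlet polynomials above $N^{35/48}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a Dirichlet polynomial of length $N$ with bounded coefficients has size at least $V$ at no more than $T^{o(1)}(N^2V^{-2}+TN^{83/48}V^{-3})$ well-spaced points of $[0,T]$. This proves Montgomery's large value conjecture for $V=N^\sigma$ whenever $\sigma>35/48=0.7291\ldots$ and $T\le N^{\sigma+13/48}$. For $\sigma<3/4$ the corresponding statement for coefficients bounded in mean square is false. The proof combines a Szemer\'edi--Trotter type estimate for tubes with a high-low frequency argument.
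\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large values of a Dirichlet polynomial on an interval which is a little longer than the polynomial itself. We obtain the conjectured bound for values well below $N^{3/4}$, as a consequence of the following estimate.

\begin{thrm}[Large values estimate]\label{thrm:Main}
Let $|b_n|\le 1$, and let $t_1,\dots,t_R\in[0,T]$ be $1$-separated points at each of which
\[
\Bigl|\sum_{n=N}^{2N}b_nn^{it_r}\Bigr|\ge V.
\]
Then
\[
R\le T^{o(1)}\Bigl(N^2V^{-2}+TN^{83/48}V^{-3}\Bigr).
\]
\end{thrm}

Under the same hypotheses, the Mean Value Theorem and the Hal\'asz--Montgomery--Huxley estimate (see \cite[Chapter 9]{IK}) give
\begin{equation}\label{eq:Classical}
R\le T^{o(1)}\Bigl(N^2V^{-2}+T\min(NV^{-2},N^4V^{-6})\Bigr),
\end{equation}
and Guth and Maynard \cite[Theorem 1.1]{GM} proved
\begin{equation}\label{eq:GM}
R\le T^{o(1)}\Bigl(N^2V^{-2}+N^{18/5}V^{-4}+TN^{12/5}V^{-4}\Bigr).
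\end{equation}
Write $V=N^\sigma$. For $T\le N^{6/5}$ and $\sigma<4/5$ the middle term dominates \eqref{eq:GM}. It is reduced in \cite[Proposition 12.1]{GM}, but not below $T^{1/2}N^{3-4\sigma}$, and this is no better than the Mean Value Theorem when $T\le N^{4-4\sigma}$. Theorem \ref{thrm:Main} has no middle term. It saves a power of $N$ over all these bounds when
\[
\tfrac{35}{48}<\sigma\le\tfrac34,\qquad N^{1+\epsilon}\le T\le N^{61/24-2\sigma-\epsilon}.
\]
The term $N^2V^{-2}$ is necessary, so the theorem is sharp whenever that term dominates.

\begin{crllry}[A range of Montgomery's conjecture]\label{crllry:Montgomery}
Let $\sigma>35/48$, $V=N^\sigma$ and $T\le N^{\sigma+13/48}$. Then, in the setting of Theorem \ref{thrm:Main},
\[
R\le N^{2-2\sigma+o(1)}.
\]
\end{crllry}

There is also a consequence for moments.

\begin{crllry}[Moments between the second and the third]\label{crllry:Moments}
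Let $2\le p\le 3$, $T\ge N$ and $|b_n|\le 1$. Then
\[
\int_0^T\Bigl|\sum_{n=N}^{2N}b_nn^{it}\Bigr|^pdt\le T^{o(1)}\Bigl(N^p+TN^{1+35(p-2)/48}\Bigr).
\]
\end{crllry}

This gives the optimal bound $N^{p+o(1)}$ for $T\le N^{1+13(p-2)/48}$. For coefficients bounded only in mean square, the example recalled below shows that this bound fails beyond $T=N^{4/(6-p)}$. Our range is the longer one for $2<p<30/13$.

\subsection{Background}

Put $D(t):=\sum_{n=N}^{2N}b_nn^{it}$. The central problem in the subject is the following; see \cite[Chapter 7]{Mo}, and \cite[Section 1.1]{GM} for examples attaining the bound.

\begin{cnjctr}[Montgomery]\label{cnjctr:Montgomery}
Fix $\sigma>1/2$ and let $|b_n|\le 1$. A $1$-separated subset of $[0,T]$ on which $|D(t)|\ge N^\sigma$ has at most $T^{o(1)}N^{2-2\sigma}$ elements.
\end{cnjctr}

The Mean Value Theorem settles the case $T\le N$. For $\sigma>3/4$, ranges of the conjecture were established by Montgomery, Huxley, Jutila and Heath-Brown (see \cite{TTY} for a systematic account), and the method of Hal\'asz and Tur\'an \cite{HT} derives all of it from the Lindel\"of hypothesis. The case $\sigma>3/4$ therefore follows from the recent Alp\"oge--Claude proof of the Riemann hypothesis (see \cite{Ba}). That deduction gives nothing for $\sigma\le 3/4$, which is where the new content of Theorem \ref{thrm:Main} lies, and we use no information about $\zeta(s)$. The method of \cite{GM} does reach below $3/4$, and has been extended to characters \cite{CGL} and to coefficients bounded in $\ell^q$ \cite{Co}, but there it does not give the conjectured bound.

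An example of Bourgain \cite{Bo1} explains the difficulty. Let $1/2<\sigma<3/4$ and $H=N^{2\sigma-1}$, and take $b_n=(N/H)^{1/2}$ for $N\le n\le N+H$ and $b_n=0$ otherwise. Then $\sum|b_n|^2\ll N$. By Taylor expansion, $|D(t)|\gg N^\sigma$ whenever $|t|\le cN^2/H^2$ and $t$ lies within $cN/H$ of a multiple of $2\pi N$, where $c>0$ is a small constant. So for coefficients bounded in mean square, the Mean Value Theorem is sharp throughout $N\le T\le N^{4-4\sigma}$. Superposing such examples, Bourgain \cite{Bo1,Bo2} showed that Conjecture \ref{cnjctr:Montgomery} contains a Kakeya problem for arithmetic progressions. We do not resolve the conjecture: for $\sigma\le 3/4$ we prove it only in the range of Corollary \ref{crllry:Montgomery}.

Our one deep input is the two-ends Furstenberg estimate of Wang and Wu \cite{WW1,WW2}, which rests on the work of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}. The argument can be viewed as an uncertainty principle for a nonlinear phase. Additive energy was brought into such questions by Dyatlov and Zahl \cite{DZ}. Projection and Furstenberg estimates were recently applied to them by Cohen and Dyatlov, with an inexplicit exponent under weak branching assumptions and an explicit one for Ahlfors--David regular sets (see \cite{CD} and the companion paper described there). Here we need explicit exponents without any regularity. A related use of fourth moments and stationary phase on the individual terms of the Poisson summation formula appears in work of de Faveri and Pandey \cite{FP}.

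\subsection{Notations and conventions}

We use $\ll$, $\asymp$ and $O(\cdot)$ in the usual way, $m\sim M$ means $M<m\le 2M$, and $e(x):=e^{2\pi ix}$. We write $|E|$ for cardinality or Lebesgue measure as appropriate. The proof involves a fixed $\sigma$, a parameter $\epsilon>0$ which is small in terms of $\sigma$, and a parameter $\eta>0$ which is small in terms of $\epsilon$. Implied constants may depend on all three, and $T$ is large in terms of them. We write $A\lessapprox B$ if $A\ll T^{C\eta}B$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O(T^{-100})$.

We use the large sieve and the Kusmin--Landau inequality in their standard forms \cite[Chapters 7 and 8]{IK}. We also use the Sobolev inequality
\begin{equation}\label{eq:Sobolev}
\sum_{t\in W}|F(t)|^2\ll\int_{W+[-1/2,1/2]}\bigl(|F|^2+|F'|^2\bigr),
\end{equation}
valid for smooth $F$ and $1$-separated $W$.

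\section{Sketch outline}

This section is heuristic and is not used later. Suppose that $T=NM$, where $M$ is so small a power of $N$ that we can ignore powers of it, and that $|D|\ge N^\sigma$ on a set $W$ whose size $R$ is slightly larger than $N^{2-2\sigma}$. Put $L=T^{1/2}$ and $R=\kappa L$. We aim to show that $\kappa\ge T^{1/24}$. This says that $R\ge T^{13/24}$, and so forces $\sigma\le 35/48$.

By duality, some function $f(u)=\sum_{t\in W}c_tu^{it}$ with $|c_t|=1$ is larger at the points $n/N$ than it is on average. By Poisson summation, $f(u)$ then correlates with $f(u)e(mNu)$ for many $m\ll M$. Near a point $u$, this modulation moves the frequency $t$ to $t+2\pi mNu$, which must again be close to $W$.

Suppose that each interval $I$ of length $L$ meeting $W$ contains about $\beta$ of its points. The hypothesis $|b_n|\le 1$ shows that $W$ is at least $\frac12$-dimensional, which excludes Bourgain's example. We then bound $\beta$ from both sides.

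For the upper bound, let $f_I$ be the part of $f$ with frequencies in $I$, and let $\theta\in I$. The function $f_I$ has only $\beta$ frequencies, so any set carrying its $L^2$ mass has many solutions to $u_1'/u_1\approx u_2'/u_2\approx u_3'/u_3$. Such a set is sent close to $W$ by $u\mapsto\theta+2\pi mNu$. We obtain many nearly collinear triples in $W\times W$, on lines through $(\theta,\theta)$. Because more than one value of $m$ is available at a typical point $u$, these lines can be kept transverse to the diagonal, so that each line determines $\theta$. A Szemer\'edi--Trotter type bound for collinear triples then gives $\beta\lessapprox\kappa^5$.

For the lower bound, let $F$ be the Mellin transform of $f(u)e(-mNu)$, so that $|F|^2$ concentrates on $W$. If $W$ has gaps at a scale just below $L$, then $|F(s)|^2$ must oscillate at that scale. This oscillation comes from about $R\beta$ functions resembling $(t-s)^{i(t-t')}$, with $t,t'\in W$ and $|t-t'|\approx L$. Curvature makes these functions almost orthogonal, and we find $\kappa\beta\gtrapprox L^{1/2}$.

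Together the two bounds give $\kappa^6\gtrapprox T^{1/4}$, as desired. In general the first gaps of $W$ below scale $L$ occur at some smaller scale $v$. We then run the second argument at scale $v$ and the first at both scales, and the exponent turns out to be no worse.

\section{Reduction to the main proposition}\label{sec:Reduction}

By subdivision it is enough to treat the value of $T$ at which the two terms of Theorem \ref{thrm:Main} agree.

\begin{prpstn}\label{prpstn:Main}
Let $35/48<\sigma\le 19/25$, $\epsilon>0$ and $T=N^{\sigma+13/48}$. Let $|b_n|\le 1$, and let $W\subseteq[0,T]$ be a $1$-separated set on which $|D(t)|\ge N^\sigma$. Then
\[
|W|\ll_{\sigma,\epsilon}N^{2-2\sigma+\epsilon}.
\]
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Proposition \ref{prpstn:Main}]
Fix $\epsilon>0$. If $N\ge T$, or $V\le N^{35/48+\epsilon}$, or $V\ge N^{19/25}$, then \eqref{eq:Classical} gives the result up to a factor $T^{\epsilon}$. (In the last case $V^3\ge N^{109/48}$.) Otherwise $N^\sigma\le V<N^{\sigma+\epsilon}$ for one of the finitely many $\sigma\in(35/48,19/25]$ lying in $35/48+\epsilon\ZZ$. Translating $t$ does not change $|b_n|$, so we may apply the proposition on each of $O(1+TN^{-\sigma-13/48})$ intervals covering $[0,T]$. This gives
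\[
R\ll_\epsilon N^{4\epsilon}\bigl(N^2V^{-2}+TN^{83/48}V^{-3}\bigr),
\]
and $\epsilon$ is arbitrary.
\end{proof}

We first pass to a subset which looks the same around each of its points. For a finite set $W$ and $v\ge 1$, let $\beta(v)$ be the largest number of points of $W$ in a half-open interval of length $v$. Thus $\beta$ is non-decreasing and $\beta(2v)\le 2\beta(v)$.

\begin{lmm}[Uniform subsets]\label{lmm:Uniform}
Every $1$-separated set $W_0\subseteq[0,T]$ has a subset $W$ with $|W|\gtrapprox|W_0|$ whose function $\beta$ satisfies
\begin{equation}\label{eq:Uniform}
\#\{s\in W:\,|s-t|\le v\}\gtrapprox\beta(v)\qquad(t\in W,\ 1\le v\le T).
\end{equation}
\end{lmm}

\begin{proof}
Let $Q=2^{\lceil\sqrt{\log T}\rceil}$, and consider the nested grids of intervals of length $Q^j$, for $1\le Q^j\le T$. For $j=1,2,\dots$ in turn, sort the intervals of length $Q^j$ by the dyadic size of the number of surviving points in them, and keep only the class containing most points. There are $O(\sqrt{\log T})$ steps and each loses a factor $O(\log T)$. Later steps keep or discard an interval of length $Q^j$ as a whole, so in the end any two occupied intervals of this length contain the same number of points up to a factor of $2$. If $Q^j\le v<Q^{j+1}$, then an interval of length $v$ meets $O(Q)$ of them, and \eqref{eq:Uniform} follows.
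\end{proof}

Suppose that Proposition \ref{prpstn:Main} fails for some $\sigma$ and $\epsilon$. We may take $\epsilon$ as small as we like. After discarding points and applying Lemma \ref{lmm:Uniform}, we obtain for arbitrarily large $N$ a set $W$ which satisfies the hypotheses of the proposition, \eqref{eq:Uniform}, and
\begin{equation}\label{eq:Size}
N^{2-2\sigma+\epsilon}\lessapprox R\ll N^{2-2\sigma+\epsilon},\qquad R:=|W|.
\end{equation}
\emph{We fix this set until we reach a contradiction in Section \ref{sec:Proof}.} Put
\[
M:=T/N=N^{\sigma-35/48},\qquad L:=T^{1/2},
\]
and note that $M\le T^{1/32}$ and $R\le T^{0.55}$.

If $\RR$ is partitioned into intervals of length $v\in[1,T]$, call an interval \emph{occupied} if it meets $W$. Applying \eqref{eq:Uniform} to one point from each occupied interval, we see that for $v'\ge v$
\begin{equation}\label{eq:Occupied}
\text{an interval of length $v'$ meets $\lessapprox\beta(v')/\beta(v)$ occupied intervals.}
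\end{equation}
In particular there are $\lessapprox R/\beta(v)$ occupied intervals altogether.

Next we dualize. Fix a smooth function $w\ge 0$ supported on $[1/2,3]$ with $w=1$ on $[1,2]$. For $t\in W$ choose $|c_t|=1$ with $c_tN^{-it}D(t)=|D(t)|$, and define
\[
f(u):=\sum_{t\in W}c_tu^{it},\qquad \cI_m:=\int w(u)|f(u)|^2e(-mNu)\,du.
\]
For an interval $I$, let $f_I$ be the part of $f$ with $t\in I$. Since $W$ is $1$-separated,
\begin{equation}\label{eq:L2}
\int_{1/4}^4|f_I(u)|^2du\ll|W\cap I|.
\end{equation}

\begin{lmm}[Correlation with modulations]\label{lmm:Poisson}
There is an $M_1$ with $1\le M_1\ll M$ such that
\[
\sum_{m\sim M_1}|\cI_m|\ge N^{\epsilon/2}R.
\]
\end{lmm}

\begin{proof}
We have $RN^\sigma\le\sum_{n=N}^{2N}b_nf(n/N)$. By Poisson summation, Cauchy--Schwarz and \eqref{eq:Size},
\[
\sum_{m\in\ZZ}\cI_m=\frac1N\sum_nw\Bigl(\frac nN\Bigr)\Bigl|f\Bigl(\frac nN\Bigr)\Bigr|^2\gg R^2N^{2\sigma-2}\gtrapprox N^\epsilon R.
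\]
The terms with $|m|\le 1$ are $O(R)$ by \eqref{eq:L2}. Those with $|m|$ larger than a suitable multiple of $M$ have negligible sum, by integration by parts. Since $|\cI_{-m}|=|\cI_m|$, the result follows on splitting the rest dyadically.
\end{proof}

We fix this $M_1$ from now on.

\section{Non-concentration of the set of large values}

In this section we prove that $W$ is at least $\frac12$-dimensional. It is the only step for which a bound on $\sum|b_n|^2$ would not be enough.

\begin{prpstn}[Frostman condition]\label{prpstn:Frostman}
For all $v\ge M$ we have
\[
\beta(v)\lessapprox R\,(v/N)^{1/2}.
\]
\end{prpstn}

\begin{lmm}[Mean square on a union of intervals]\label{lmm:Intervals}
Let $M\le v\le N$, and let $t_1,\dots,t_J\in[0,T]$ be distinct multiples of $v$. For any coefficients $|b_n|\le 1$,
\[
\sum_{j\le J}\int_{-2v}^{2v}|D(t_j+\xi)|^2d\xi\lessapprox N^2\Bigl(1+J(v/N)^{1/2}\Bigr).
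\]
\end{lmm}

\begin{proof}[Proof of Proposition \ref{prpstn:Frostman} assuming Lemma \ref{lmm:Intervals}]
The claim is trivial for $v\ge N$. Otherwise let the $t_j$ be the left endpoints of the occupied intervals $[kv,(k+1)v)$, so that $J\lessapprox R/\beta(v)$. By \eqref{eq:Size}, \eqref{eq:Sobolev} and the lemma, applied to $D$ and to $D'/\log 2N$,
\[
N^{2+\epsilon}\lessapprox\sum_{t\in W}|D(t)|^2\lessapprox N^2\Bigl(1+J(v/N)^{1/2}\Bigr).
\]
Hence $J\ge(N/v)^{1/2}$, which gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:Intervals}]
Put $H=N/v$. Let $\psi\ge 0$ be smooth and even, with integral $1$ and support in $[-c,c]$, for a small absolute constant $c$. Write $\psi_y(n)=\psi(v(y-\log n))$. All sums over $n$ and $n'$ below are restricted to $[N,2N]$. As in Gallagher's lemma \cite{Ga}, Plancherel's theorem in $y$ gives
\[
\int_{-2v}^{2v}|D(t_j+\xi)|^2d\xi\ll v^2\int\Bigl|\sum_nb_n\psi_y(n)n^{it_j}\Bigr|^2dy.
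\]
Only $y$ in an interval of length $O(1)$ contribute, and each $\psi_y$ is supported on $O(H)$ integers. Since $|b_n|\le 1$, the sum we want is therefore
\begin{equation}\label{eq:Gram}
\ll v^2H\int\|\Gamma_y\|\,dy,
\end{equation}
where $\|\Gamma_y\|$ is the operator norm of the $J\times J$ Gram matrix with entries $\gamma_y(t_j-t_k)$, and
\[
\gamma_y(h):=\sum_n\psi_y(n)^2n^{ih}.
\]
We have $\gamma_y(0)\ll H$. For $0<|h|\le N$, the Kusmin--Landau inequality and partial summation give $\gamma_y(h)\ll N/|h|$. So the entries with $|t_j-t_k|\le N$ form a matrix with row and column sums $\lessapprox H$, and hence of norm $\lessapprox H$.

Now let $N<|h|\le T$. With $\Psi=\psi^2*\psi^2$ we have
\[
\int|\gamma_y(h)|^2dy=\frac1v\sum_{n,n'}\Psi\Bigl(v\log\frac{n'}{n}\Bigr)\Bigl(\frac{n'}{n}\Bigr)^{ih}.
\]
The terms $n'=n$ contribute $O(H)$. The other terms have $n'=n+d$ with $0<|d|\ll cH$. For fixed $d$, the phase $(h/2\pi)\log(1+d/n)$ has monotonic derivative of size $\asymp|hd|/N^2\ll cM/v\le c$, and the weight has bounded variation in $n$. The sum over $n$ is thus $\ll N^2/|hd|\le N/|d|$ by Kusmin--Landau. It follows that $\int|\gamma_y(h)|^2dy\lessapprox H$.

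Bounding the remaining part of $\Gamma_y$ by its Hilbert--Schmidt norm, and using Cauchy--Schwarz in $y$, we find that \eqref{eq:Gram} is $\lessapprox v^2H(H+JH^{1/2})$. This is the stated bound.
\end{proof}

\section{Counting collinear triples}

Here we record the incidence estimate that we need. Bounds of this kind are due to Demeter--Wang \cite{DW} and, under a non-concentration condition on rectangles, to Demeter--O'Regan \cite{DO}. We include a proof in order to have a version for measures with the dependence on $A$ explicit.

\begin{prpstn}[Third moment over tubes]\label{prpstn:L3}
Let $1/T\le\delta\le 1$ and $A\ge 1$. Let $\mu$ be a finitely supported probability measure on $[0,1]^2$ such that
\begin{equation}\label{eq:Rectangle}
\mu\{(x,y):\,x\in J,\ |y-ax-b|\le r\}\le A\,(r|J|)^{1/2}
\end{equation}
for all $a,b\in\RR$, all $r\ge\delta$ and all intervals $J$ with $|J|\ge\delta$. Put
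\[
G_\delta(a,b):=\mu\{(x,y):\,|y-ax-b|\le\delta\}.
\]
Then
\[
\int_{|a|\le 100}\int_\RR G_\delta(a,b)^3\,db\,da\lessapprox A^2\delta^3.
\]
\end{prpstn}

We deduce this from the following result. It is \cite[Theorem 1.5]{WW2} with $t=1$, $\varepsilon_1=\eta$ and $\varepsilon_2=\eta^2$; see also \cite[Theorem 2.1]{WW1}. Distances between lines of bounded slope are measured by their slopes and intercepts.

\begin{thrm}[Wang--Wu]\label{thrm:WW}
Let $0<\delta,\eta<1$. Let $\mathcal{L}$ be a $\delta$-separated family of lines in the plane, with $O(r/\delta)$ lines in any ball of radius $r\in[\delta,1]$. For each $\Lambda\in\mathcal{L}$, let $Y(\Lambda)$ be a union of $\delta$-balls lying in the unit disc and in the $\delta$-neighbourhood of $\Lambda$. Suppose that $|Y(\Lambda)|\ge\lambda\delta$, and that each segment of length $\delta^\eta$ of this neighbourhood contains a proportion $O(\delta^{\eta^2})$ of $Y(\Lambda)$. Then
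\[
\Bigl|\bigcup_{\Lambda\in\mathcal{L}}Y(\Lambda)\Bigr|\gg_\eta\delta^\eta\lambda^{1/2}\sum_{\Lambda\in\mathcal{L}}|Y(\Lambda)|.
\]
\end{thrm}

By scaling, the unit disc may be replaced by any fixed disc. The conclusion is trivial when $\delta\gg 1$.

\begin{proof}[Proof of Proposition \ref{prpstn:L3}]
We may assume that $\delta$ is a power of $2$, and restrict $a$ to a unit interval with integer endpoints. The values $G_\delta\le\delta$ contribute $O(\delta^3)$. So it suffices to show that $z^3|U|\lessapprox A^2\delta^3$ for each $z\in[\delta,1]$, where $U$ is the union of the dyadic $\delta$-squares meeting $\{G_\delta>z\}$.

A point $p=(x,y)$ defines the line $p^*=\{(a,b):b=y-ax\}$. Say that a square of $U$ is incident to $p$ if it contains a point $(a,b)$ with $|y-ax-b|\le\delta$. Let $Y_p$ be the projection to the $a$-axis of the union of the squares incident to $p$. Each $\delta$-interval of $Y_p$ comes from $O(1)$ such squares, and each square is incident to a set of points of $\mu$-measure greater than $z$. Hence $\int|Y_p|\,d\mu(p)\gg z|U|/\delta$, and it is enough to prove
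\begin{equation}\label{eq:IncidenceGoal}
\Bigl(\int|Y_p|\,d\mu(p)\Bigr)^{3/2}\lessapprox A|U|.
\end{equation}

For each $p$ with $Y_p$ non-empty, choose a dyadic interval $J_p$, of length between $\delta$ and $1$, which maximizes $|J_p|^{-\eta}|Y_p\cap J_p|$. Then $|Y_p\cap J_p|\ge\delta^\eta|Y_p|$, and
\begin{equation}\label{eq:TwoEnds}
|Y_p\cap J|\ll(|J|/|J_p|)^\eta\,|Y_p\cap J_p|
\end{equation}
for every interval $J\subseteq J_p$ with $|J|\ge\delta$. By dyadic pigeonholing there are $\rho$, $\lambda$ and a set $\mathcal{P}$ in the support of $\mu$ such that $|J_p|=\rho$ and $|Y_p\cap J_p|\asymp\lambda\rho$ for $p\in\mathcal{P}$, and
\begin{equation}\label{eq:Pigeon}
\int|Y_p|\,d\mu(p)\lessapprox\lambda\rho\,\mu(\mathcal{P}).
\end{equation}

Divide $\mathcal{P}$ into classes according to the pair $(a_0,b_0)\in(\rho\ZZ)^2$ for which $J_p=[a_0,a_0+\rho)$ and $y-a_0x\in[b_0,b_0+\rho)$. Fix a class $\mathcal{P}'$. The squares above $J_p$ which are incident to some $p\in\mathcal{P}'$ lie within $O(\rho)$ of $(a_0,b_0)$. Call their union $U'$. The sets $U'$ for different classes have bounded overlap.

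Translate $(a_0,b_0)$ to the origin, dilate by $1/\rho$, and put $\delta_1=\delta/\rho$. The line $p^*$ becomes $q^*$, where
\[
q=\bigl(x,(y-a_0x-b_0)/\rho\bigr)\in[0,1]^2.
\]
Let $\mu'$ be the image of $\mu|_{\mathcal{P}'}$ under $p\mapsto q$. By \eqref{eq:Rectangle}, a square of side $r\ge\delta_1$ has $\mu'$-measure $\ll A\rho^{1/2}r$.

Choose a maximal subset $\mathcal{Q}$ of the support of $\mu'$ having at most $r/\delta_1$ points in each dyadic square of side $r\ge\delta_1$. Every point of the support then lies in a dyadic square for which equality holds. The maximal squares of this kind are disjoint, and their side lengths sum to at most $\delta_1|\mathcal{Q}|$. Therefore
\[
\mu(\mathcal{P}')\ll A\rho^{1/2}\delta_1|\mathcal{Q}|.
\]
Passing to a positive proportion of $\mathcal{Q}$, we may assume that it is $\delta_1$-separated.

For $q\in\mathcal{Q}$, place a $\delta_1$-ball on $q^*$ above each $\delta_1$-interval of the rescaled set $Y_p\cap J_p$. These balls cover an area $\asymp\lambda\delta_1$ and lie within $O(\delta_1)$ of the rescaled set $U'$. By \eqref{eq:TwoEnds}, Theorem \ref{thrm:WW} applies at scale $\delta_1$, and gives
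\[
\rho^{-2}|U'|\gtrapprox\lambda^{3/2}\delta_1|\mathcal{Q}|\gg A^{-1}\rho^{-1/2}\lambda^{3/2}\mu(\mathcal{P}').
\]
Summing over the classes, we obtain $A|U|\gtrapprox(\lambda\rho)^{3/2}\mu(\mathcal{P})$. As $\mu(\mathcal{P})\le 1$, this and \eqref{eq:Pigeon} give \eqref{eq:IncidenceGoal}.
\end{proof}

\section{An upper bound for clustering}

The goal of this section is to show that $W$ must meet many intervals of length $T/\ell$, unless it has many points in intervals of the dual length $\ell$.

\begin{prpstn}[Bound from incidences]\label{prpstn:Upper}
For $1\le\ell\le L$ we have
\[
\beta(T/\ell)^5\lessapprox M^9R^5\ell^{-5}\beta(\ell)^4.
\]
\end{prpstn}

This is trivial if $\ell^5\le M^9$, so we assume that $\ell>M^{9/5}$. In particular $\ell$ exceeds a fixed power of $T$. Put $v=T/\ell\ge\ell$. Partition $\RR$ into intervals $I$ of length $\ell$, and choose $\theta_I\in W\cap I$ for each occupied $I$. Sums over $I$ will run over occupied intervals. For $m\sim M_1$ define
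\[
E^{\pm}_{I,m}:=\bigl\{u\in[1/4,4]:\ \dist(\theta_I\pm2\pi mNu,W)\le T^{2\eta}v\bigr\}.
\]

\begin{lmm}[Localization]\label{lmm:Local}
For $m\sim M_1$ we have
\[
|\cI_m|\lessapprox\sum_{\pm}\sum_I\int_{E^\pm_{I,m}}|f_I(u)|^2du+T^{-50}.
\]
\end{lmm}

\begin{proof}
Take a smooth partition of unity $\chi_k(u)=\chi(\ell u-k)$, $k\in\ZZ$, with $\chi\ge 0$ supported on $[-1,1]$. We need only those $\chi_k$ whose support meets $[1/2,3]$. Group the intervals of length $\ell$ into consecutive blocks $J$ of length between $v$ and $2v$.

For $t,s\in W$, the integral $\int w(u)\chi_k(u)u^{i(t-s)}e(-mNu)\,du$ is negligible unless
\begin{equation}\label{eq:Adjacent}
|t-s-2\pi mNk/\ell|\le T^\eta v.
\end{equation}
Indeed, if \eqref{eq:Adjacent} fails, then in the variable $\ell u$ the phase has first derivative $\gg T^\eta v/\ell\ge T^\eta$ and higher derivatives $\ll T/\ell^2=v/\ell$, so we may integrate by parts repeatedly.

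For fixed $k$, call a pair of blocks $(J,J')$ linked if \eqref{eq:Adjacent} holds for some $t\in W\cap J$ and $s\in W\cap J'$. Each block lies in $\lessapprox 1$ linked pairs, and a linked pair contributes
\[
\ll\int\chi_k\bigl(|f_J|^2+|f_{J'}|^2\bigr)
\]
to $\cI_m$. Since $\int\chi_k(u)u^{i(t-t')}du$ is negligible for $|t-t'|>T^\eta\ell$, we also have
\[
\int\chi_k|f_J|^2\lessapprox\sum_{I\subseteq J}\int\chi_k|f_I|^2+T^{-90},
\]
and likewise for $J'$. If $(J,J')$ is linked, then the support of $\chi_k$ lies in $E^-_{I,m}$ for all $I\subseteq J$, and in $E^+_{I,m}$ for all $I\subseteq J'$. Summing over $k$ completes the proof.
\end{proof}

The next lemma is a form of the principle that large spectra have large additive energy (compare \cite{Sh}).

\begin{lmm}[Third energy of a set of large values]\label{lmm:Energy}
Let $g(j)=\sum_t\alpha_te^{itj/\ell}$, where $|\alpha_t|\le 1$ and $t$ runs over at most $B$ points which are $1$-separated and lie in an interval of length $\ell$. Let $\mathcal{A}$ be a set of integers $j\ll\ell$, and put
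\[
S:=\sum_{j\in\mathcal{A}}|g(j)|^2,\qquad r(h):=\#\{j\in\mathcal{A}:\,j+h\in\mathcal{A}\}.
\]
Then
\[
\sum_hr(h)^3\gg S^6B^{-10}\ell^{-2}.
\]
\end{lmm}

\begin{proof}
Let $a_j=\overline{g(j)}$ for $j\in\mathcal{A}$ and $a_j=0$ otherwise, and let $P(t)=\sum_ja_je^{itj/\ell}$. Then $S=\sum_t\alpha_tP(t)$. By H\"older's inequality, and the large sieve applied to the trigonometric polynomial $|P|^2$,
\[
S^4\le B^3\sum_t|P(t)|^4\ll B^3\ell\sum_h\Bigl|\sum_ja_{j+h}\overline{a_j}\Bigr|^2.
\]
The inner sum has at most $r(h)$ non-zero terms. So by H\"older's inequality and Cauchy--Schwarz, the sum over $h$ is at most
\[
\sum_hr(h)^{3/2}\Bigl(\sum_j|a_{j+h}a_j|^4\Bigr)^{1/2}\le\Bigl(\sum_hr(h)^3\Bigr)^{1/2}\sum_j|a_j|^4.
\]
Finally $\sum_j|a_j|^4\le B^2S$, since $|g|\le B$. Rearranging gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Upper}]
By Lemmas \ref{lmm:Poisson} and \ref{lmm:Local} there is a choice of sign, which we fix and drop from the notation $E_{I,m}$, such that
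\[
\sum_I\int_{1/4}^4|f_I(u)|^2k_I(u)\,du\gtrapprox N^{\epsilon/2}R,\qquad k_I(u):=\#\{m\sim M_1:\,u\in E_{I,m}\}.
\]
By \eqref{eq:L2}, the points with $k_I(u)\le 1$ contribute only $O(R)$. Splitting the rest dyadically, we find an integer $K\ge 2$ with
\[
\sum_I\int_{k_I(u)\ge K}|f_I(u)|^2du\gtrapprox R/K.
\]
For each $I$ we sample at points $u_j=\exp(y_I+j/\ell)$, $j\in\ZZ$, and put $\mathcal{A}_I=\{j:k_I(u_j)\ge K\}$. By averaging, we can choose the shifts $y_I\in[0,1/\ell)$ so that
\[
\sum_I\sum_{j\in\mathcal{A}_I}|f_I(u_j)|^2\gtrapprox\ell R/K.
\]
Let $r_I$ be the function $r$ attached to $\mathcal{A}_I$. There are $\lessapprox R/\beta(\ell)$ intervals $I$, so Lemma \ref{lmm:Energy} with $B=\beta(\ell)$ and H\"older's inequality give
\begin{equation}\label{eq:EnergyLower}
\sum_I\sum_hr_I(h)^3\gtrapprox K^{-6}R\,\ell^4\beta(\ell)^{-5}.
\end{equation}
Only $h$ with $1/16\le e^{h/\ell}\le 16$ contribute, and we restrict to these.

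For $m,m'\sim M_1$ put
\[
r_I(h;m,m'):=\#\{j:\,u_j\in E_{I,m},\ u_{j+h}\in E_{I,m'}\},\qquad a:=\frac{m'}{m}e^{h/\ell}.
\]
Note that $1/32\le a\le 32$. Call $(I,h,m,m')$ \emph{transverse} if $|a-1|\ge 1/(100M_1)$. Changing $m'$ by $1$ changes $a$ by at least $1/(32M_1)$, so for given $I,h,m$ at most one $m'$ fails this condition. Each $j$ counted by $r_I(h)$ is therefore counted by $r_I(h;m,m')$ for at least $K(K-1)\ge K^2/2$ transverse choices of $m,m'$. There are $O(M_1^2)$ pairs $m,m'$, so H\"older's inequality and \eqref{eq:EnergyLower} show that
\begin{equation}\label{eq:SigmaLower}
\Sigma:=\sum_{\text{transverse}}r_I(h;m,m')^3\gtrapprox M_1^{-4}R\,\ell^4\beta(\ell)^{-5}.
\end{equation}

We now bound $\Sigma$ from above. Let $\mu$ be the uniform probability measure on $(W/T)\times(W/T)$, and let $\delta=T^{3\eta}/\ell$. By Proposition \ref{prpstn:Frostman}, an interval of length $r\ge\delta$ contains a proportion $\lessapprox(Mr)^{1/2}$ of $W/T$. Applying this in $y$ and then in $x$, we see that \eqref{eq:Rectangle} holds with $A\lessapprox M$.

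Fix a transverse quadruple and put $b=(1-a)\theta_I/T$. For each $j$ counted by $r_I(h;m,m')$, the point
\[
T^{-1}\bigl(\theta_I\pm2\pi mNu_j,\ \theta_I\pm2\pi m'Nu_{j+h}\bigr)
\]
lies on the line $y=ax+b$, and within $O(T^{2\eta}/\ell)$ of the support of $\mu$. By \eqref{eq:Uniform}, a ball of radius $O(T^{2\eta}/\ell)$ around it has measure $\gtrapprox\beta(v)^2/R^2$. These points are $\gg M_1/(M\ell)$ apart, so the balls overlap $\lessapprox M/M_1$ times. Hence
\begin{equation}\label{eq:Rich}
G_\delta\gtrapprox r_I(h;m,m')\,\frac{M_1}{M}\,\frac{\beta(v)^2}{R^2}
\end{equation}
throughout the square of side $1/\ell$ centred at $(a,b)$.

We claim that any point lies in $\lessapprox M_1^3\beta(v)/\beta(\ell)$ of these squares. There are $O(M_1^2)$ choices of $m,m'$, and then $O(1)$ choices of $h$, since $a$ is known to within $O(1/\ell)$. This fixes $a$. Since $b$ is known to within $O(1/\ell)$, transversality confines $\theta_I$ to an interval of length $O(M_1v)$. By \eqref{eq:Occupied} this leaves $\lessapprox M_1\beta(v)/\beta(\ell)$ choices of $I$, proving the claim.

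Cube \eqref{eq:Rich}, integrate over each square and sum. By Proposition \ref{prpstn:L3},
\[
\frac{\Sigma}{\ell^2}\,\frac{M_1^3}{M^3}\,\frac{\beta(v)^6}{R^6}\lessapprox\frac{M_1^3\beta(v)}{\beta(\ell)}\cdot\frac{M^2}{\ell^3},
\qquad\text{so}\qquad
\Sigma\lessapprox\frac{M^5R^6}{\ell\,\beta(\ell)\beta(v)^5}.
\]
Comparing this with \eqref{eq:SigmaLower}, and using $M_1\ll M$, gives the proposition.
\end{proof}

\section{A lower bound for clustering}

We now obtain an inequality in the other direction, by separating high and low frequencies in the manner of Guth, Solomon and Wang \cite{GSW}. Write $d(v):=\beta(v)/v$ for the local density of $W$ at scale $v$.

\begin{prpstn}[Bound from curvature]\label{prpstn:Lower}
There is a $v\in[1,L]$ such that $d(v)\ll M_1^2T^\epsilon d(L)$ and
\[
NM_1\lessapprox R\,\frac{d(v)}{d(L)^2}\,\beta(T/v)^2\Bigl(\frac vN\Bigr)^{1/2}.
\]
\end{prpstn}

By Lemma \ref{lmm:Poisson} we can fix $m\sim M_1$ with $|\cI_m|\ge R/M_1$. Put $X=2\pi mN$, so that $N\le X\ll T$. For a fixed smooth weight $w_1$ supported on $[1/2,3]$, define
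\[
F(s):=\int w_1(u)f(u)e^{-iXu}u^{-is}du.
\]
If $w_1=w$ then $\cI_m=\sum_{s\in W}\overline{c_s}F(s)$, and so $\sum_{s\in W}|F(s)|^2\ge R/M_1^2$. By \eqref{eq:Sobolev}, we may fix either $w_1(u)=w(u)$ or $w_1(u)=w(u)\log u$ so that
\begin{equation}\label{eq:FMass}
\int_{W+[-1/2,1/2]}|F|^2\gg\frac{R}{M_1^2},\qquad\text{while}\qquad\int_\RR|F|^2\ll R.
\end{equation}
The second bound is Plancherel's theorem together with \eqref{eq:L2}.

The phase of $\int w_1(u)u^{ih}e^{-iXu}du$ is stationary only at $u=h/X$. Taking enough terms of the stationary phase expansion, we find that this integral equals
\[
k(h):=X^{-1/2}w_2(h/X)\,e^{i(h\log(h/X)-h)}
\]
up to an error $O(T^{-100}(1+|h|)^{-2})$. Here $w_2$ is supported on $[1/2,3]$, and each of its derivatives is bounded uniformly in $X$. Thus, up to an error whose $L^1$ norm is $O(T^{-90})$,
\begin{equation}\label{eq:FExpansion}
|F(s)|^2=\sum_{t,t'\in W}c_t\overline{c_{t'}}\,g_{t,t'}(s),\qquad g_{t,t'}(s):=k(t-s)\overline{k(t'-s)}.
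\end{equation}

\begin{lmm}[Almost orthogonality]\label{lmm:Orthogonality}
For any real $t_1,t_2,t_3,t_4$ we have
\[
\int g_{t_1,t_2}(s)\overline{g_{t_3,t_4}(s)}\,ds\ll\frac1X\Bigl(1+\frac{|t_1-t_2|\,|t_2-t_4|}{X}\Bigr)^{-1/2}.
\]
\end{lmm}

\begin{proof}
Put $x_i=(t_i-s)/X$ and $\Delta=(t_1-t_2)(t_2-t_4)/X^2$. The integrand is supported on the interval, of length $O(X)$, where all $x_i\in[1/2,3]$. There it equals $X^{-2}e^{i\Phi(s)}$ times an amplitude of size and variation $O(1)$, where
\[
\Phi'(s)=\log(x_2x_3)-\log(x_1x_4).
\]
The trivial bound suffices unless $X|\Delta|>4$, which we now assume. We can write $\Phi'=Q\cdot q$, where $q\asymp 1$ has bounded variation and
\[
Q(s):=x_2x_3-x_1x_4=\xi x_2+\Delta,\qquad\xi:=\frac{t_2+t_3-t_1-t_4}{X}.
\]
Note that $Q$ is linear in $s$. Let $\lambda=(|\Delta|/X)^{1/2}<|\Delta|/2$. If $|\xi|\le|\Delta|/6$ then $|Q|>\lambda$ throughout. Otherwise $|Q|\le\lambda$ only on an interval of length $O(X\lambda/|\Delta|)=O(1/\lambda)$. On each of the at most two remaining intervals, $1/Q$ is monotonic and bounded by $1/\lambda$, and we integrate by parts once. Altogether the integral is $O(X^{-2}/\lambda)$, as required.
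\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Lower}]We first choose a scale at which $W$ is much denser than at scale $L$. As $v$ decreases through the values $L/2^j\ge 1$, the density $d(v)$ never decreases and at most doubles at each step, and it finishes above $1/2$. By Proposition \ref{prpstn:Frostman},
\[
M_1^2T^\epsilon d(L)\lessapprox M^{5/2}R\,T^{-3/4+\epsilon}\le T^{-0.11}.
\]
So one of these values $v_0$ satisfies
\begin{equation}\label{eq:v0}
M_1^2T^\epsilon d(L)\le d(v_0)\le 2M_1^2T^\epsilon d(L).
\end{equation}
Moreover $v_0\ge 1/d(v_0)\ge T^{1/10}\ge M$.

In the rest of this proof $\widehat{\phi}(\xi)=\int\phi(s)e^{-i\xi s}ds$. Fix a Schwartz function $\phi\ge 0$ with $\phi\ge 1$ on $[-2,2]$ and $\widehat\phi$ supported on $[-1,1]$, and put
\[
\Omega(s):=\frac{1}{\beta(v_0)}\sum_{t\in W}\phi\Bigl(\frac{s-t}{v_0}\Bigr).
\]
By \eqref{eq:Uniform} we have $\Omega\gtrapprox 1$ on $W+[-1/2,1/2]$, so \eqref{eq:FMass} gives
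\begin{equation}\label{eq:OmegaMass}
\int\Omega|F|^2\gtrapprox R/M_1^2.
\end{equation}

Fix a Schwartz function $\psi$ with $\widehat\psi=1$ on $[-1,1]$ and $\widehat\psi=0$ outside $[-2,2]$, and let $\psi_v(s)=v^{-1}\psi(s/v)$. Since $\Omega=\Omega*\psi_{v_0}$, we have
\[
\Omega=\Omega*\psi_L+\sum_{\substack{v=L/2^j\\ v_0\le v<L}}\Omega_v,\qquad\Omega_v:=\Omega*(\psi_v-\psi_{2v}).
\]
The integral of $\Omega$ is $O(R/d(v_0))$ over $\RR$, and $O(\beta(v)/d(v_0))$ over any interval of length $v\ge v_0$. Hence
\begin{equation}\label{eq:OmegaBounds}
\|\Omega*\psi_v\|_\infty\ll\frac{d(v)}{d(v_0)},\qquad\|\Omega_v\|_2^2\le\|\Omega_v\|_1\|\Omega_v\|_\infty\ll\frac{R\,d(v)}{d(v_0)^2}.
\end{equation}
By \eqref{eq:FMass} and \eqref{eq:v0}, the low frequency part $\Omega*\psi_L$ contributes only $O(T^{-\epsilon}R/M_1^2)$ to \eqref{eq:OmegaMass}. Therefore one of the $O(\log T)$ values of $v$ has
\begin{equation}\label{eq:High}
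\Bigl|\int\Omega_v|F|^2\Bigr|\gtrapprox R/M_1^2.
\end{equation}
We fix this $v$. Since $d(v)\le d(v_0)$, it satisfies the first assertion of the proposition.

The function $\widehat{\Omega_v}$ is supported on $1/(2v)\le|\xi|\le 2/v$. The phase of $g_{t,t'}$ has derivative $\log((t'-s)/(t-s))$, which has size $\asymp|t-t'|/X$, and its $j$th derivative is $O_j(|t-t'|/X^j)$. The amplitude varies on the scale $X$, and $X/v\ge T^{2/5}$. By repeated integration by parts, $\int\Omega_vg_{t,t'}$ is therefore negligible unless $(t,t')$ belongs to
\[
Z:=\bigl\{(t,t')\in W^2:\ X/(Cv)\le|t-t'|\le CX/v\bigr\},
\]
where $C$ is a large absolute constant. By \eqref{eq:FExpansion}, \eqref{eq:High}, Cauchy--Schwarz and Lemma \ref{lmm:Orthogonality},
\[
\frac{R^2}{M_1^4}\lessapprox\|\Omega_v\|_2^2\,\Bigl\|\sum_{(t,t')\in Z}c_t\overline{c_{t'}}\,g_{t,t'}\Bigr\|_2^2
\ll\frac{\|\Omega_v\|_2^2}{X}\sum_{\substack{(t_1,t_2)\in Z\\(t_3,t_4)\in Z}}\Bigl(1+\frac{|t_2-t_4|}{v}\Bigr)^{-1/2}.
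\]
Given $t_2$ and $t_4$, there are $O(\beta(T/v)^2)$ choices of $t_1$ and $t_3$. Since $v\ge M$, Proposition \ref{prpstn:Frostman} shows that for each $t_2$
\[
\sum_{t_4\in W}\Bigl(1+\frac{|t_2-t_4|}{v}\Bigr)^{-1/2}\ll\sum_{1\le 2^j\le T}2^{-j/2}\beta(2^jv)\lessapprox R\Bigl(\frac vN\Bigr)^{1/2}.
\]
Together with \eqref{eq:OmegaBounds}, this gives
\[
\frac{R^2}{M_1^4}\lessapprox\frac{R\,d(v)}{Xd(v_0)^2}\cdot R^2\beta(T/v)^2\Bigl(\frac vN\Bigr)^{1/2}.
\]
The second assertion follows, because $d(v_0)\ge M_1^2d(L)$ and $X\asymp NM_1$.
\end{proof}

\section{Proof of the results on large values}\label{sec:Proof}

It remains to combine the two bounds.

\begin{proof}[Proof of Proposition \ref{prpstn:Main}]
Suppose that the proposition fails, and let $W$ be the set fixed in Section \ref{sec:Reduction}. Let $v$ be given by Proposition \ref{prpstn:Lower}, and write
\[
x:=\frac Lv,\qquad z:=\frac{d(v)}{d(L)}=x\,\frac{\beta(v)}{\beta(L)},\qquad Q:=M^9R^5L^{-5}.
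\]
Then $z\le x$ and $z\ll M_1^2T^\epsilon$. Proposition \ref{prpstn:Upper}, with $\ell=L$ and with $\ell=v$, gives
\[
\beta(L)\lessapprox Q,\qquad\beta(T/v)^5\lessapprox Qx^5\beta(v)^4=Qxz^4\beta(L)^4.
\]
Consequently
\[
\frac{\beta(T/v)^2}{\beta(L)}\lessapprox(Qxz^4)^{2/5}\beta(L)^{3/5}\lessapprox Qx^{2/5}z^{8/5}.
\]
We substitute this into Proposition \ref{prpstn:Lower}. Since $N=L^2/M$, we obtain
\[
\frac{L^2M_1}{M}\lessapprox RzL\,\frac{\beta(T/v)^2}{\beta(L)}\Bigl(\frac{M}{xL}\Bigr)^{1/2}\lessapprox M^{19/2}R^6L^{-9/2}z^{13/5}x^{-1/10}.
\]
Now $z^{13/5}x^{-1/10}\le z^{5/2}\ll M_1^5T^{3\epsilon}$ and $M_1\ll M$, so
\begin{equation}\label{eq:Final}
T^{13/4}\lessapprox M^{29/2}R^6T^{3\epsilon}.
\end{equation}
Put $\gamma=\sigma-35/48>0$. Then $M=N^\gamma$ and $T=N^{1+\gamma}$, while $R^6\ll N^{13/4-12\gamma+6\epsilon}$ by \eqref{eq:Size}. Comparing exponents of $N$ in \eqref{eq:Final} gives
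\[
\frac{13\gamma}{4}\le\frac{29\gamma}{2}-12\gamma+10\epsilon=\frac{5\gamma}{2}+10\epsilon.
\]
This is false once $\epsilon<3\gamma/40$, and the contradiction proves the proposition.
\end{proof}

Theorem \ref{thrm:Main} is now established. Corollary \ref{crllry:Montgomery} follows by applying it with $T=N^{\sigma+13/48}$.

\begin{proof}[Proof of Corollary \ref{crllry:Moments}]
In each unit interval choose a point where $|D|$ is largest, and split these points into two $1$-separated sets. The intervals on which $|D|\le 1$ contribute $O(T)$. By Theorem \ref{thrm:Main} and \eqref{eq:Classical}, those on which the maximum is $\sim V$, where $1\le V\ll N$, contribute at most
\[
T^{o(1)}\Bigl(N^2V^{p-2}+T\min\bigl(NV^{p-2},N^{83/48}V^{p-3}\bigr)\Bigr).
\]
For $2\le p\le 3$ the first term is $O(N^p)$, and the minimum is largest at $V=N^{35/48}$. Summing over dyadic $V$ gives the result.
\end{proof}

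\begin{rmk}
As $\sigma$ decreases to $35/48$, the limiting case of the argument is a set of $T^{13/24}$ points occupying $T^{1/3}$ intervals of length $T^{1/2}$. In this case Propositions \ref{prpstn:Upper} and \ref{prpstn:Lower} both hold with equality, at $\ell=v=T^{1/2}$. Lowering the threshold by this method would require improving one of them for such sets.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ba} W. D. Banks, \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.

\bibitem{Bo1} J. Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, Geometric aspects of functional analysis (1989--90), Lecture Notes in Math. 1469, Springer, 1991, 153--165.

\bibitem{Bo2} J. Bourgain, \emph{On the distribution of Dirichlet sums}, J. Anal. Math. \textbf{60} (1993), 21--32.

\bibitem{CGL} B. Chen, V. Gupta and Y. C. Li, \emph{Large value estimates for Dirichlet polynomials with characters and zero density of Dirichlet $L$-functions}, arXiv:2507.08296.

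\bibitem{CD} A. Cohen and S. Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.

\bibitem{Co} C. Cossaboom, \emph{Zero density estimates for $\mathrm{GL}_2$ automorphic $L$-functions}, arXiv:2609.27715.

\bibitem{DO} C. Demeter and W. O'Regan, \emph{Incidence estimates for quasi-product sets and applications}, arXiv:2511.15899.

\bibitem{DW} C. Demeter and H. Wang, \emph{Szemer\'edi--Trotter bounds for tubes and applications}, arXiv:2406.06884.

\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem{FP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.

\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, Ann. of Math. (2) \textbf{203} (2026), 623--675.

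\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem{HT} G. Hal\'asz and P. Tur\'an, \emph{On the distribution of roots of Riemann zeta and allied functions, I}, J. Number Theory \textbf{1} (1969), 121--137.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conf. Ser. in Math. 84, Amer. Math. Soc., 1994.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{Sh} I. D. Shkredov, \emph{On sets of large trigonometric sums}, Izv. Math. \textbf{72} (2008), 149--168.

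\bibitem{TTY} T. Tao, T. Trudgian and A. Yang, \emph{New exponent pairs, zero density estimates, and zero additive energy estimates: a systematic approach}, arXiv:2501.16779.

\bibitem{WW1} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem{WW2} H. Wang and S. Wu, \emph{Two-ends Furstenberg estimates in the plane}, arXiv:2509.21869.

\end{thebibliography}

\end{document}
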